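\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\N}{\mathcal N}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Intrinsic volumes of hyperplane sections do not determine a symmetric convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension $n\ge4$ we find two non-congruent origin-symmetric convex bodies whose central hyperplane sections have equal surface areas. The same holds for each intrinsic volume $V_i$, $1\le i\le n-2$. For sections of higher codimension, we prove uniqueness for a generic smooth body.
\end{abstract}

Fix $1\le i\le k\le n-1$, and suppose that two origin-symmetric convex bodies $K,L\subset\R^n$ satisfy
\begin{equation}\label{pb}
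V_i(K\cap E)=V_i(L\cap E)\quad\text{for every $k$-dimensional subspace }E,
\end{equation}
where $V_i$ is the $i$-th intrinsic volume. Must $K$ be equal to $L$? For $i=k$ the answer is yes (Minkowski, Funk). For $i<k$ this is the higher-dimensional form of Gardner's question on perimeters of sections \cite[Problem 7.6]{G}. For surface area, uniqueness is known among polytopes (Yaskin \cite{Y}) and along analytic deformations of the ball (Howard, Ryabogin, Rusu and Zvavitch \cite{HRRZ}). Bodies of revolution in $\R^3$ were treated in unpublished work of Howard, Nazarov, Ryabogin and Zvavitch. Without symmetry there are counterexamples (Ryabogin and Yaskin \cite{RY}). We settle the case of hyperplanes, for all $i$.

Our starting point is the method of Barthe, Fradelizi and Maurey \cite{BFM} for the Busemann-Petty problem. Rotation invariance turns a spherical Radon transform into an Abel integral in one variable, which one splits into a local part and a smooth part. We apply this to the derivative of (\ref{pb}), a weighted Radon transform. Rotation invariant weights were studied one harmonic at a time by Quinto \cite{Q2}. Boman \cite{B}, and Goncharov and Novikov \cite{GN}, found positive weights for which injectivity fails; our weight, however, has to come from a convex body.
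\medskip

We call a body {\em smooth} if it is convex and origin-symmetric, with positive curvature and $C^\infty$ radial function $\rho_K$. Functions on $S^{n-1}$ are even, $H^s$ is the Sobolev space, and $d=(k-1)/2$. For a $C^\infty$ weight $\Omega(u,E)$, even in $u\in S^{n-1}\cap E$, put
\[R_\Omega F(E)=\int_{S^{n-1}\cap E}\Omega(u,E)F(u)\,du,\qquad R=R_1 .\]
We use the following classical facts (\cite[Ch.~VI]{GS}, \cite{Q1}). The operator $R_\Omega$ maps $H^s$ to $H^{s+d}$, with a norm controlled by finitely many derivatives of $\Omega$. The product $R^*_{\Omega'}R_\Omega$ is a pseudodifferential operator of order $-2d$ on projective space, depending continuously on the weights. Up to a positive constant, its principal symbol at a unit covector $(u,\xi)$ is the mean of $\Omega\Omega'$ over $\{E:\ u\in E\subset\xi^\perp\}$. So if $\Omega>0$, then $R_\Omega$ has finite-dimensional kernel and closed range, and $F$ is $C^\infty$ whenever $R_\Omega F$ is. If moreover $k=n-1$, then $R_\Omega$ is Fredholm of index $0$, because $R$ is an isomorphism \cite{S}.

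Let $j=k-i\ge1$, and let $\V$ send $\phi=\log\rho_K$ to the function $E\mapsto V_i(K\cap E)$. We check at the end that $\V$ is a real-analytic map $H^s\to H^{s+d}$ for a large integer $s$, which we fix. By the first variation formula, its derivative at a smooth body is
\[T_K=R_{\Omega_K},\qquad \Omega_K=c\,\rho_K^k\,\sigma_j(\text{principal curvatures of }K\cap E)>0,\]
where $\sigma_j$ is the elementary symmetric function. Let $\Pi$ be a projection onto harmonics of bounded degree which is injective on $\ker T_K$. The inverse function theorem gives an analytic map $\Psi$ such that, near $\log\rho_K$,
\begin{equation}\label{left}
\phi=\Psi(\V\phi,\Pi\phi).
\end{equation}

\step{Theorem } {\em Let $n\ge4$ and $1\le i<k\le n-1$.

{\rm(a)} If $k=n-1$, there are two non-congruent smooth bodies $K,L$, with real-analytic boundaries, which satisfy {\rm(\ref{pb})}.

{\rm(b)} If $k\le n-2$, the smooth bodies $K$ for which {\rm(\ref{pb})} has a smooth solution $L\ne K$ form a meagre set in the $C^\infty$ topology.}

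\step{Remark.} Thus volume is the only intrinsic volume whose values on central hyperplane sections determine symmetric bodies. We do not know whether the meagre set in (b) is empty. The proof of (a) is also valid for $n=3$, but its main difficulty appears for $i\ge2$, where the equation in one variable is not of Volterra type.

The mechanism is the following. The cylinder $B^{n-i}\times\R^i$ has two infinitesimal deformations which the sections do not detect. After closing the cylinder far away, they give a $2\times2$ determinant. We can choose its sign by bending the wall slightly, and a change of sign forces a bifurcation.

\step{Proof.} We start with (a), by computing $T_K$ when $K$ is invariant under $G=O(j+1)\times O(i)$, acting on $\R^n=\R^{j+1}\times\R^i$. Set
\[\alpha=\frac j2,\quad\beta=\frac{i-1}2,\quad\gamma=\beta+\frac32,\quad q=\lceil\alpha\rceil,\quad
I^\beta f(w)=\int_w^\infty\frac{(x-w)^{\beta-1}}{\Gamma(\beta)}f(x)\,dx .\]
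For $\beta=0$ the kernel is the Dirac mass. Negative orders are defined by $I^{-\beta}=I^{l-\beta}(-\partial)^l$. On any half-line, $I^\beta$ is injective on functions with $\int|f|x^{\beta-1}dx<\infty$; this is Abel's theorem in the variable $1/x$.

For $\omega\in S^j$ and $z\in\R^i$, write $x=\zeta^2=|z|^2$. Let $(r\omega,rz)\in\partial K$, with outer normal $(\omega\cos\theta,\zeta^{-1}z\sin\theta)$, and let $\eta=\cos\theta+\zeta\sin\theta$. Here $r,\theta,\eta$ are functions of $x$. The principal curvatures $\kappa_0,\kappa_1,\kappa_2$ have multiplicities $1$, $j$, $i-1$, and
\begin{equation}\label{curv}
\kappa_0\,dx=\frac{2\zeta\eta}{r}\,d\theta,\qquad\kappa_1=\frac{\cos\theta}r,\qquad\kappa_2=\frac{\sin\theta}{r\zeta}.
\end{equation}
Let $S_l$ be $\sigma_j$ of these $n-1$ numbers with one $\kappa_l$ deleted (for $i=1$, put $S_2=S_0$).

Take $\xi=(\sqrt y\,e,-e')$, with unit vectors $e,e'$. Then $(\omega,z)\in\xi^\perp$ means $\langle z,e'\rangle=\sqrt y\langle\omega,e\rangle$. Let $w$ be the square of this number and let $v=y-w$; {\em the relation $y=w+v$ is kept throughout}. The components of $\xi$ along the three principal subspaces have squared lengths $\eta^2w/x$, $v$ and $1-w/x$. By Meusnier's theorem, $\sigma_j$ of the curvatures of $K\cap\xi^\perp$ is therefore $(1+y)^\alpha W$, where
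\[W=\frac{vS_1+(1-w/x)S_2+(w/x)\eta^2S_0}{Q^{\alpha+1}},\qquad Q=1+v+(\eta^2-1)\frac wx .\]
The Radon transform of a function homogeneous of degree $1-n$ is $\sqrt{1+y}$ times its integral over $\omega\in S^j$ and over the above hyperplane of $z$'s.

Fix a spherical harmonic $Y\ne0$ of degree $4$ on $S^j$, and let $X_4\subset H^s$ consist of the functions $F=r^{1-n}f(x)Y(\omega)$. Polar coordinates in that hyperplane and the Funk-Hecke formula give $T_KF=c\sqrt{1+y}\,Y(e)U(y)$, with
\begin{equation}\label{U}
U(y)=\int_0^yv^{\alpha-1}\int_w^\infty\frac{(x-w)^{\beta-1}}{\Gamma(\beta)}A(x,w,v)f(x)\,dx\,dv,
\end{equation}
\[A=\Bigl(1+\frac1y\Bigr)^\alpha\Bigl(\frac yw\Bigr)^{1/2}P\Bigl(\frac wy\Bigr)W,\qquad
P(u)=u^2-\frac6ju(1-u)+\frac{3(1-u)^2}{j(j+2)}.\]
The polynomial $P(u^2)$ is the Gegenbauer polynomial of degree $4$. Hence $P$ is orthogonal to $1$ and $u$ for the weight $(1-u)^{\alpha-1}u^{-1/2}$ on $(0,1)$.

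\step{The infinite cylinder.} Here $r=\eta=S_0=S_2=1$ and $S_1=0$, so $v^{\alpha-1}W$ equals
\[p(v)=v_+^{\alpha-1}(1+v)^{-\alpha-1},\qquad\int p=1/\alpha .\]
Let $\N$ be the space of continuous functions $f=O(x^{-\gamma})$ on $[0,\infty)$ for which $U=0$. Put $\varphi=w^{-1/2}I^\beta f$ and $M(f)=\int_0^\infty\varphi$. The number $M(f)$ is a positive constant times $\int_{\R^i}f(|z|^2)\,dz$. Multiplying the equation by $y^2$ and taking Laplace transforms, we get
\[\hat p\,\hat\varphi''-\frac6j\,\hat p'\hat\varphi'+P(0)\,\hat p''\hat\varphi=0\qquad(\lambda>0).\]
Hence $\dim\N\le2$. If $\dim\N=2$, then {\em $M$ does not vanish identically on $\N$.} Indeed, the Wronskian of a basis is $c\,\hat p^{6/j}$, which has a non-zero limit at $0$. But $\varphi=O(w^{-2})$ gives $\hat\varphi'=O(|\log\lambda|)$, and $M(f)=0$ would give $\hat\varphi=O(\lambda|\log\lambda|)$.

We shall also have to invert the convolution by $p$. If $y\ge1$, and $\psi$ is bounded on $\R$ and continuous on $[y-\sqrt y,y]$, then
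\begin{equation}\label{dec}
|\psi(y)|\le C\,\|p*\psi\|_{C^q[y-\sqrt y,\,y]}+Cy^{-1/4}\|\psi\|_\infty .
\end{equation}
To see this, note that $(v(1+v)p)'=\alpha p$, so $h=e^{-\lambda/2}\hat p$ solves $h''=(\frac14+\frac\alpha\lambda)h$. Suppose $h(\lambda_0)=0$ with ${\rm Re}\,\lambda_0\ge0$. Then $\lambda_0\ne0$, and integration along $\lambda_0+\R_+$ gives $-\int|h'|^2=\int(\frac14+\frac\alpha\lambda)|h|^2$. Real parts show that this is impossible.

Next, $p-v_+^{\alpha-1}e^{-v}$ has $q$ integrable derivatives. So $(1+\lambda)^\alpha\hat p$ is $\Gamma(\alpha)$ plus the transform of a function in $L^1(\R_+)$. It has no zero in the closed right half-plane, so its reciprocal is also a constant plus such a transform (Paley and Wiener \cite{PW}). Thus $\mu*(1+\partial)^qp=\delta_0$ for a finite measure $\mu$ on $\R_+$.

Fix a $C^\infty$ function $\chi$, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac12,\infty)$, and let $\vartheta(w)=\chi(1+(w-y)/\sqrt y)$. The difference $p*(\vartheta\psi)-\vartheta\,(p*\psi)$ has kernel $p(v)(\vartheta(w)-\vartheta(w+v))$, so its $C^q$ norm is $O(y^{-1/4})\|\psi\|_\infty$. Applying $\mu*(1+\partial)^q$ proves (\ref{dec}).

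\step{Long bodies.} Call $\nu\ge0$ {\em admissible} if it is an even $C^\infty$ function with $\nu''>0$ and with $\nu',\nu''$ bounded. We also regard $\nu$ as a radial function on $\R^i$, with Laplacian $\Delta\nu$. It will range over a segment of admissible functions, and all estimates are uniform on that segment.

For large $\La$ and $0<\ep\le1$, define $K$ by
\[\frac1r=1+\frac{\nu(\zeta)}\La\ \text{ on the {\em wall} }x\le\La,\qquad
\frac1r=\frac{\sqrt{1+x}}\varrho\ \text{ on the {\em cap} }x\ge\La+\ep .\]
The radius $\varrho\sim\sqrt\La$ is chosen so that the two expressions agree at $x=\La+\ep/2$, where the second has the larger slope. On the {\em rim} $[\La,\La+\ep]$ we join them by a regularized maximum, continuously in $\nu$. Then $1/r$ has positive second derivative in $\zeta$, and $K$ is smooth. On the wall, (\ref{curv}) gives
\begin{equation}\label{wall}
r,\eta,S_0,S_2=1+O(\La^{-1/2}),\qquad S_1=O(\La^{-1}),\qquad\La S_1-\Delta\nu\to0 .
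\end{equation}

Let $\W$ be the plane of $C^\infty$ functions on the sphere that correspond to
\[U(y)=\chi(y/\La)\,\bigl(a\,y^{-3/2}+b\,\La^{-1}y^{-1/2}\bigr),\qquad a,b\in\R .\]
Let $Z=\{F\in X_4:\ T_KF\in\W\}$; we identify $F$ with $f$. Deforming the weight to $1$ shows that $T_K$ has index $0$ on $X_4$, so $\dim Z\ge2$. The elements of $Z$ are $C^\infty$. We put
\[\|f\|=|a|+|b|+\sup_{x\le\La+\ep}(1+x)^\gamma|f(x)| .\]
This is a norm on $Z$, since $T_K$ is a multiple of $R$ on functions supported in the cap. We show at the end that
\begin{equation}\label{rim}
|f'|\le C(\La)\|f\|\quad\text{on the rim, with $C(\La)$ independent of }\ep .
\end{equation}
We choose $\ep=\ep(\La)$ so that $\ep\,C(\La)\le\La^{-\gamma-1}$.

\step{Claim.} {\em Let $\La\to\infty$ along a sequence, let the functions $\nu$ converge in their segment to $\nu_\infty$, and let $f\in Z$ with $\|f\|=1$. Along a subsequence, $f$ converges locally uniformly to a non-zero $f_\infty\in\N$, and}
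\[a\to P(0)M(f_\infty),\qquad b\to P(0)M(f_\infty\Delta\nu_\infty).\]

We first deduce (a). Choose two points such that evaluation at them is injective on $\N$. By the Claim, for large $\La$ this evaluation is an isomorphism $Z\to\R^2$ with uniformly bounded inverse. Passing to the limit, $\dim\N=2$, and the basis of $Z$ dual to the evaluations converges to the dual basis $f^1,f^2$ of $\N$. The determinant of $T_K:Z\to\W$, in this basis and the coordinates $(a,b)$, tends to
\[P(0)^2M(f_*\Delta\nu),\qquad\text{where } f_*=M(f^1)f^2-M(f^2)f^1 .\]
We know that $f_*\ne0$ and $M(f_*)=0$. So the marginal of $f_*(|z|^2)$ on a line, which is a multiple of $I^\beta f_*(t^2)$, takes both signs. Let $m\ge0$ be an even, convex, non-constant $C^\infty$ function, with $m''$ compactly supported in the set where this marginal has a given sign. For small $\delta>0$, the function
\[\nu(z)=\int_{S^{i-1}}m(\langle z,e'\rangle)\,de'+\delta\sqrt{1+|z|^2}\]
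is admissible, and $M(f_*\Delta\nu)$ has the given sign. Join the two functions obtained in this way by a segment, and fix a large $\La$. We get a path $K_\tau$, $0\le\tau\le1$, of smooth $G$-invariant bodies along which $\dim Z=2$ and the determinant changes sign.

\step{From the change of sign to two bodies.} We use Krasnosel'skii's degree argument, in the form given by Fitzpatrick and Pejsachowicz \cite{FP}.

The properties just obtained survive small perturbations of the path. We may thus take $1/\rho_{K_\tau}$ to be polynomials, and then replace them by $(1-\delta)/\rho_{K_\tau}+\delta$. For $\delta=1$ we have the ball. By the analytic Fredholm theorem, $T_{K_0}$ and $T_{K_1}$ are invertible on $H^s$ for all but finitely many $\delta\in[0,1]$. We fix a small such $\delta$, and write $T_\tau=T_{K_\tau}$.

The $O(i)$-invariant functions split into spaces $X_l$, defined like $X_4$, with one copy for each element of a basis of harmonics of even degree $l$ on $S^j$. The action of $T_\tau$ on a copy depends only on $l$.

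There is an $l_0$ such that every $T_\tau$ is invertible on the sum of the spaces with $l>l_0$. Otherwise, the index being $0$, we would find an orthonormal sequence in the kernels of operators $T_\tau$ with $\tau$ converging. This contradicts the Fredholm property of the limit.

For $l\le l_0$ choose a finite-dimensional $\W_l$ transversal to all the images $T_\tau X_l$, with $\W_4=\W$. Let $d_l(\tau)$ be the determinant of $T_\tau:T_\tau^{-1}\W_l\to\W_l$ in a continuous basis. Let $m$ be the largest $l$ such that $d_l(0)d_l(1)<0$; thus $m\ge4$. Consider the two groups
\[O(2)\times O(j-1)\times O(i)\qquad\text{and}\qquad D_m\times O(j-1)\times O(i),\]
where $D_m$ is dihedral of order $2m$. They have the same invariant harmonics in degrees $l<m$, and the second has exactly one more in degree $m$. So for one of them, the product of the $d_l$, taken with multiplicities over the invariant harmonics, changes sign.

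Restrict to the functions invariant under that group, and let $\W'$ be the sum of the corresponding copies of the $\W_l$. Put
\[\Phi_\tau(F)=\V(\log\rho_{K_\tau}+F)-\V(\log\rho_{K_\tau}).\]
By the implicit function theorem, the small solutions of $\Phi_\tau(F)\in\W'$ form a graph over a ball of $T_\tau^{-1}\W'$, continuously in $\tau$. On these graphs, $\Phi_\tau$ is a homotopy of maps between spaces of the same finite dimension. On every small sphere its degree is $1$ at one end and $-1$ at the other. Hence $\Phi_\tau(F)=0$ for some $\tau$ and some arbitrarily small $F\ne0$. Then $K=K_\tau$ and $\rho_L=\rho_Ke^F$ satisfy (\ref{pb}), and $L$ is convex with positive curvature.

Apply (\ref{left}) to $\log\rho_L\circ g$, for rotations $g$ near the identity. Since $\V(\log\rho_L)=\V(\log\rho_K)$ is analytic on the sphere, the right side is analytic in $g$. So $\rho_L$ is analytic.

Finally, suppose that $L=gK$ with $g\in O(n)$. Then $g$ preserves the function $\xi\mapsto V_i(K\cap\xi^\perp)$. This function is at least $c\La^{i/2}$ on $\R^{j+1}$, and is $O(\La^{(i-1)/2})$ on $\R^i$. Its symmetry group has the same Lie algebra as $G$, because the complement $\R^{j+1}\otimes\R^i$ of this algebra in $so(n)$ is irreducible under $G$. So $g$ permutes the two factors, and it cannot exchange them. Thus $g\in G$ and $L=K$, a contradiction.

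\step{Proof of the Claim.} Write $f=f_1+f_2+f_3$ according to wall, rim and cap, and correspondingly $U=U_1+U_2+U_3$. We shall find functions $g_l$ with $U_l=I^\beta g_l$ on $y\ge4$, so that
\begin{equation}\label{sum}
g_1+g_2+g_3=I^{-\beta}U\qquad(y\ge4).
\end{equation}
We use the variable $t=y/\La$ and put $G_l(t)=\La^\gamma g_l(\La t)$.

\smallskip
{\em The cap.} There $W=c(1+y)^{-\alpha}$, and (\ref{U}) gives $U_3=I^\beta g_3$ for all $y$, with
\[g_3(y)=c\int_0^1(1-u)^{\alpha-1}u^{\beta-1/2}P(u)f_3(uy)\,du .\]
So $g_3=0$ on $[0,\La+\ep]$, and the orthogonality of $P$ yields
\begin{equation}\label{mom}
\int_1^\infty G_3(t)\,t^{\beta-1}dt=\int_1^\infty G_3(t)\,t^{\beta-2}dt=0 .
\end{equation}

\smallskip
{\em Near and far parts.} For $f_1$ and $f_2$, we split $A$ into a near part $A^\sharp=\chi(w)\chi(w/y)A$, extended by $0$ to $w\le0$, and a far part $(1-\chi(w/y))A$. Their sum is $A$ when $y\ge4$. Put $w_*=\max(w,1+v)$, so that $w_*\ge y/2$.

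For fixed $x$ and $v$, and for $w<x$, we have
\begin{gather*}
\frac{(x-w)^{\beta-1}}{\Gamma(\beta)}\bigl(A^\sharp(x,w,v)-A^\sharp(x,x,v)\bigr)=I^\beta\bigl[\tilde A(x,\cdot,v)\bigr](w),\\
\tilde A(x,w,v)=-\frac{I^{1-\beta}\bigl[(x-\cdot)_+^\beta\,\partial_wA^\sharp\bigr](w)}{\Gamma(\beta)(x-w)} ,
\end{gather*}
as one checks on the powers of $x-w$. Here $\tilde A=0$ if $w>x$ or $\beta=0$. The function $\tilde A$ is smooth up to $w=x$, where it equals $-\beta\,\partial_wA^\sharp$. Since $I^\beta$ commutes with translations, the near part of (\ref{U}) is $I^\beta$ of
\begin{equation}\label{near}
\int_0^\infty v^{\alpha-1}\bigl[A^\sharp(w,w,v)f(w)+J(w,v)\bigr]dv,\qquad J(w,v)=\int_w^\infty\tilde A(x,w,v)f(x)\,dx .
\end{equation}

To estimate $\tilde A$, cut $\partial_wA^\sharp$ into smooth dyadic pieces supported in $w\simeq D$, where $1+v\lesssim D\lesssim x$. Suppose that $\partial_w^lA^\sharp=O(m_DD^{-l})$ there, for all $l\ge1$. By scaling, the piece contributes $O(x^{\beta-1}m_DD^{-\beta-l})$ to $\partial^l_w\tilde A$, and it contributes nothing to the right of its support. Therefore, for $l\ge0$,
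\begin{equation}\label{dy}
|\partial_w^l\tilde A|\le Cx^{\beta-1}\sum_{w_*\lesssim D\lesssim x}m_D\,D^{-\beta-l}.
\end{equation}
The same applies to the $v$-derivatives of $A^\sharp$.

\smallskip
{\em The wall.} By (\ref{wall}), for $w\le x\le\La$ and all $l,l'\ge0$,
\[\partial_w^l\partial_v^{l'}\bigl(A^\sharp-(1+v)^{-\alpha-1}\bigr)=O\bigl(w_*^{-1/2-l}(1+v)^{-\alpha-1/2-l'}\bigr).\]
Note that $v^{\alpha-1}(1+v)^{-\alpha-1/2}$ is integrable. Let $\psi(x)=A^\sharp(x,x,0)x^\gamma f_1(x)$, extended by $0$. This function is bounded, and $A^\sharp(x,x,0)=1+O(x^{-1/2})$.

The first term of (\ref{near}), multiplied by $y^\gamma$, differs from $p*\psi$ by
\[\int_0^y v^{\alpha-1}\Bigl[\Bigl(\frac yw\Bigr)^\gamma A^\sharp(w,w,v)-\frac{A^\sharp(w,w,0)}{(1+v)^{\alpha+1}}\Bigr]w^\gamma f_1(w)\,dw .\]
The bracket vanishes at $v=0$, so we may differentiate $q$ times in $y$ with $w$ fixed. The integral and these derivatives are $O(y^{-1/2})$.

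By (\ref{dy}), the functions $\partial_v^{l'}J$ and $\partial_w\partial_v^{l'}J$ are $O(w_*^{-\gamma-1/2}(1+v)^{-\alpha-1/2-l'})$. Differentiating once with $v$ fixed, then $q-1$ times with $w$ fixed, we see that the second term of (\ref{near}) is $O(y^{-\gamma-1/2})$ together with $q$ derivatives.

For the far part, $w^{1/2}v^{\alpha-1}(1-\chi(w/y))A$, read as $0$ for $w\ge y/2$, equals
\[P(0)\bigl(y^{-3/2}+S_1y^{-1/2}\bigr)+O\Bigl(\bigl(\sqrt{(1+w)/y}+\La^{-1/2}\bigr)y^{-3/2}(1+t)\Bigr).\]
The error keeps its size under powers of $y\partial_y$. We integrate, using $I^\beta|f_1|=O((1+w)^{-3/2})$, and apply $I^{-\beta}$. Write $I^{-\beta}y^{-3/2}=c_1y^{-\gamma}$ and $I^{-\beta}y^{-1/2}=c_2y^{1-\gamma}$, where $c_1,c_2>0$. Altogether, for $y\ge4$,
\begin{equation}\label{g1}
y^\gamma g_1=p*\psi+c_1a_1+c_2b_1t+O\bigl((y^{-1/2}+\La^{-1/2})(1+t)\bigr),
\end{equation}
where $a_1=P(0)M(f_1)$ and $b_1=P(0)M(\La S_1f_1)$. The error bound also holds for $q$ derivatives in $y$.

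\smallskip
{\em The rim.} Here $\theta$ increases from $o(1)$ to $\pi/2-o(1)$, while $r\to1$, $\kappa_2\to0$ and $\eta\simeq1+\sqrt\La\,\theta$. We have $S_0=O(1)$ and $S_l=\kappa_0S_l'+O(1)$ for $l=1,2$, where $S'_l=O(1)$ is $\sigma_{j-1}$ of the curvatures with $\kappa_0$ and one $\kappa_l$ deleted.

The function $W$ and its images under powers of $w\partial_w$ and $(1+v)\partial_v$ are $O(W^*)$, where $W^*=((1+v)\kappa_0+Q)Q^{-\alpha-1}$. Now $Q\simeq1+v+w\eta^2/\La$, and $\kappa_0\,dx\simeq d(1+\sqrt\La\theta)^2$ by (\ref{curv}). Hence
\begin{equation}\label{W*}
\int_{\rm rim}\kappa_0\,dx\le C\La,\qquad\int_{\rm rim}W^*dx\le\frac{C\La\,(1+v)^{1-\alpha}}{1+y}.
\end{equation}
Let $\ell=\La^\gamma\sup|f_2|\le1$. We estimate the three contributions to $g_2$.

\smallskip
-- The first term of (\ref{near}) vanishes for $y<\La$ and for $y>4\La+4$. By (\ref{W*}), it is $O(\ell\La^{-\gamma})$ for $y\ge\La+2$, and so is its $L^1$ norm on $[\La,\La+2]$.

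\smallskip
-- The second term vanishes for $y>4\La+4$. By (\ref{dy}) and (\ref{W*}), it is $O(\ell\La^{-3/2}y^{-\beta})$. For $y<\La$, its $l$-th derivative is $O(\ell\La^{-3/2}y^{-\beta-l})$.

\smallskip
-- In the far part $v\simeq y$, so $W^*\le C(1+\kappa_0)y^{-\alpha}$. Integrating first in $w$, the $l$-th derivative of the far part of $U_2$ is $O(\ell\La^{-3/2}y^{-l}(1+t)^{-1/2})$. Applying $I^{-\beta}$ multiplies this bound by $y^{-\beta}$.

\smallskip\noindent
In summary,
\begin{equation}\label{g2}
G_2^{(l)}=O(\ell t^{-\beta-l})\ \text{ on }[4/\La,1),\qquad G_2=O(\ell t^{-\beta-1/2})\ \text{ for }t\ge1+2/\La,
\end{equation}
and the $L^1$ norm of $G_2$ on the remaining interval tends to $0$. By (\ref{sum}) and (\ref{g1}), $G_3$ obeys the same bounds for $t>1$, with $1$ in place of $\ell$.

Pass to a subsequence along which $\La^\gamma f(\La)\to f_0$. By (\ref{rim}), $\La^\gamma f\to f_0$ uniformly on the rim. Measure $w$ and $v$ in units of $\La$, so that $w+v=t$. Since $S_1'\to\cos^{j-1}\theta$, the quantity $v^{\alpha-1}\int_{\rm rim}W\,dx$, computed in the original variables, tends to
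\[v^\alpha\int_0^{\pi/2}\frac{2\sin\theta\cos^{j-1}\theta\,d\theta}{(v+w\sin^2\theta)^{\alpha+1}}
=v^\alpha\int_0^1\frac{u^{\alpha-1}du}{(t-wu)^{\alpha+1}}=\frac1{\alpha t}.\]
By (\ref{W*}) and dominated convergence, $\La^{3/2}U_2(\La t)$ tends, as a distribution, to
\[\frac{f_0}{\alpha\sqrt t}\int_0^{\min(t,1)}\frac{(1-w)^{\beta-1}}{\Gamma(\beta)}P\Bigl(\frac wt\Bigr)\frac{dw}{\sqrt w}=I^\beta G_\infty(t),\qquad
G_\infty=\frac{f_0}\alpha\,\frac{P(1/t)}{t^{\beta+1/2}}\,{\bf 1}_{t>1}.\]
(For the equality, substitute $t/w$ for the variable of integration in $I^\beta$.) By (\ref{g2}) and the injectivity of $I^\beta$, $G_2\to G_\infty$ weakly. In particular, by Ascoli's theorem, $G_2\to0$ in $C^q$ on $[\frac12,1)$.

\smallskip
{\em Matching at the rim.} We may assume that $c_1(a-a_1)\to a'$ and $c_2(b-b_1)\to b'$. For $t\ge\frac12$, equations (\ref{sum}) and (\ref{g1}) give
\[(p*\psi)(\La t)+t^\gamma(G_2+G_3)=a'+b't+o(1)(1+t).\]
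On $[\La/2,\La)$ this says that $p*\psi=a'+b'y/\La+o(1)$ in $C^q$. Applying (\ref{dec}) to $\psi-\alpha(a'+b')$ at $y=\La$, we find $f_0=\alpha(a'+b')$.

For $t>1$ we have $(p*\psi)(\La t)\to0$ boundedly. So $t^{\beta+1/2}G_3$ tends weakly to $P_1(1/t)$, where
\[P_1(u)=a'u+b'-(a'+b')P(u).\]
By (\ref{mom}), $P_1$ is orthogonal to $1$ and $u$ for the weight $u^{-1/2}$ on $(0,1)$. Also $P_1(1)=0$, so $P_1$ is orthogonal to $P_1/(1-u)$. This forces $P_1=0$. As $P$ has degree exactly $2$, we conclude that
\begin{equation}\label{zero}
a'=b'=f_0=0 .
\end{equation}

\smallskip
{\em Compactness.} Fix $X$, and let $\chi_1(x)$ be a compactly supported cutoff equal to $1$ on $[0,3X]$. On the part $y\le2X$ of the sphere, $T_KF=0$ for large $\La$. On this set, $T_K((1-\chi_1)F)$ is bounded in $C^\infty$, for the following reasons.

For the wall and the rim, we use the integral over $\omega$ which led to (\ref{U}). In it, $w$ and $v$ are smooth functions of $\xi$, and $x-w\ge x/3$. The wall gives a bounded contribution, and the rim gives $O(\La^{-3/2})$ by (\ref{W*}). For the cap, $U_3=I^\beta g_3$ is $O(\La^{-3/2})$ with all its derivatives. By (\ref{mom}) it is divisible by $y^2$, and $y^2Y(e)$ is smooth.

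Let $\chi_2(y)$ be a cutoff equal to $1$ on $[0,X]$ and supported in $[0,2X)$. We have shown that $R^*R_{\chi_1\chi_2\Omega_K}F$ is bounded in $C^\infty$. The weights $\chi_1\chi_2\Omega_K$ converge in $C^\infty$ to that of the cylinder, so these operators are uniformly elliptic at the covectors with $x,y\le X$. On the other hand, $F$ is an eigenfunction of the Laplacian in $\omega$, with a fixed eigenvalue. The symbol of this Laplacian vanishes only when $v=0$, and then $y=w\le x$.

The two equations thus form an elliptic system over $\{x<X\}$. Since $F$ is bounded on the support of $\chi_1$, it is bounded in $C^1$ on $\{x\le X/2\}$. Hence a subsequence of $f$ converges locally uniformly to some $f_\infty=O(x^{-\gamma})$. For fixed $y$ we have $U_2(y),U_3(y)\to0$, so $f_\infty\in\N$ by dominated convergence. The limits of $a$ and $b$ follow from (\ref{wall}) and (\ref{zero}).

Suppose that $f_\infty=0$. Then $a,b,a_1,b_1,\ell$ all tend to $0$. By (\ref{sum}), (\ref{g1}) and (\ref{g2}), $p*\psi$ and its first $q$ derivatives are $O(y^{-1/2})+o(1)$ on $[4,\La)$. By (\ref{dec}), $|\psi(y)|\le Cy^{-1/4}+o(1)$ on $[8,\La]$. Together with the local convergence to $0$, this gives $\|f\|\to0$, which is false. The Claim is proved.

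\step{If $k\le n-2$}: we use a transversality argument of Sard-Smale type. The smooth bodies whose boundary has an open set of umbilics form a meagre set, which we discard. Let $K$ be one of the other bodies, and let $L\ne K$ be a smooth solution of (\ref{pb}). We first show that $T_K$ has infinite rank modulo the range of $T_L$.

If not, $T_K=T_LB$ up to finite rank, with $B$ bounded. Applying $R^*$, we see that $B$ is pseudodifferential up to a compact operator; let $b(u,\xi)$ be its symbol. Applying $R^*_{\Omega'}$ for arbitrary $\Omega'$, we get
\[\Omega_K(u,E)=b(u,\xi)\,\Omega_L(u,E)\qquad(u\in E\subset\xi^\perp).\]
Fix $u$, and write $E=\R u\oplus E'$ with $E'\subset u^\perp$. Consider a pencil $E'=E''\oplus\R e$, where the unit vector $e$ runs over a plane orthogonal to $E''$ in $u^\perp$. It lies in a hyperplane because $k\le n-2$, so $\Omega_K/\Omega_L$ is constant along it.

Put $\phi=\log\rho_K$, $g_K={\rm Id}+\nabla\phi\otimes\nabla\phi$ and $h_K=g_K-\nabla^2\phi>0$. Then
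\[\Omega_K=c\rho_K^{\,i}\,\frac{N_K}{D_K^{1+j/2}},\qquad D_K=\det g_K|_{E'}=1+|{\rm proj}_{E'}\nabla\phi|^2,\]
where $N_K$ is the coefficient of $t^j$ in $\det(g_K+th_K)|_{E'}$. Along a pencil, $N_K$ and $D_K$ are positive binary quadratic forms, hence irreducible. From $N_K^2D_L^{j+2}=cN_L^2D_K^{j+2}$ it follows that $D_K/D_L$ is constant along pencils, and so independent of $E'$. Taking $E'$ orthogonal to both gradients, we see that this ratio is $1$. Thus $\nabla\log\rho_L=\pm\nabla\phi$ at every point.

On the open set where the two gradients differ, $g_L=g_K$ and $h_L=2g_K-h_K$. Relative to $g_K$, the values of $\sigma_j$ on $h_K|_{E'}$ and on $(2g_K-h_K)|_{E'}$ are then proportional. By interlacing, a subspace spanned by top eigenvectors of $h_K$ maximizes the first and minimizes the second. So both are constant, and the point is an umbilic. The open set is therefore empty, and $L$ is a dilate of $K$. By (\ref{pb}), $L=K$, a contradiction.

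Now take $\Psi$ and $\Pi$ as in (\ref{left}) for the body $L$, with $\Pi$ of rank $N$. For every solution $(K',L')$ of (\ref{pb}) near $(K,L)$ in $H^s$, the function $\phi=\log\rho_{K'}$ satisfies
\[\V(\Psi(\V\phi,t))-\V\phi=0\]
for some $t$ in a small closed ball of $\R^N$. By what precedes, some $N+1$ components of this equation have an invertible derivative along an $(N+1)$-dimensional space of $C^\infty$ functions $\phi$. In a small closed neighbourhood, the functions $\phi$ that solve these components for some such $t$ form a closed set. This set meets each translate of that space in a set of dimension at most $N$, so it is nowhere dense in $C^\infty$. Countably many such neighbourhoods cover all the pairs $(K,L)$, and (b) follows.

\medskip
Two points remain to be justified. The first is (\ref{rim}). Fix $\La$ and let $\|f\|=1$; bounds are now uniform in $\ep$ but may depend on $\La$. Let $\Xi(w,v)$ be the bracket in (\ref{near}) for $f_1+f_2$. This function and all its $v$-derivatives are $O(1+\kappa_0(w))$ for $0\le w\le\La+\ep$, and $\int_0^{\La+\ep}\kappa_0=O(1)$.

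On $[\La/2,\La+\ep]$ we have $g_3=0$. There, the far parts, the function $I^{-\beta}U$ and the contribution of $w<0$ to (\ref{near}) have bounded derivatives of all orders. By (\ref{sum}), so does $\int_0^yv^{\alpha-1}\Xi(w,v)\,dw$. Abel inversion of order $\alpha$ turns this integral into
\[\Xi(y,0)+\int_0^y\Xi_1(w,y-w)\,dw,\]
where $\Xi_1$ obeys the same bounds as $\Xi$ and $\Xi_1(w,0)=\alpha\,\partial_v\Xi(w,0)$. The last expression therefore has a bounded derivative on the rim. Since $\tilde A=-\beta\,\partial_wA$ on the diagonal, this reads
\[(Af)'+(\alpha\,\partial_vA+\beta\,\partial_wA)f=O(1),\]
where $A$ and its partial derivatives are taken at $(x,x,0)$.

At that point, $A=(1+1/x)^\alpha S_0\eta^{-j}$ is bounded below, and
\[\alpha\,\partial_vW+\beta\,\partial_wW=\kappa_0\eta^{-j-2}\bigl(\alpha S_1'-\beta S_2'/x\bigr)+O(1).\]
Moreover $S_0\eta^{-j}$ is $\sigma_j$ of the numbers $\kappa_1/\eta$ and $\kappa_2/\eta$, taken with their multiplicities. Their $\theta$-derivatives are $-\zeta/(r\eta^2)$ and $1/(r\zeta\eta^2)$. So (\ref{curv}) gives
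\[(S_0\eta^{-j})'=-\kappa_0\eta^{-j-2}\bigl(\alpha S_1'-\beta S_2'/x\bigr)+O(1).\]
The terms in $\kappa_0$ cancel, and $f'=O(1)$, as required.

\medskip
The second point is the analyticity of $\V$. The number $V_i(K\cap E)$ is a constant times the integral of $\sigma_{j-1}$ over the boundary of $K\cap E$. Hence it is the integral over $S^{n-1}\cap E$ of an analytic function of $\phi$ and of its derivatives of order at most $2$ along this sphere.

Apply a product $Z^I$ of at most $s$ infinitesimal rotations. By equivariance they fall on $\phi$, and in each term at most one factor receives more than $s/2$ of them. Integrating by parts on $S^{n-1}\cap E$, we remove the tangential derivatives from the factor which receives the most. Thus $Z^I\V\phi$ is a finite sum of terms $R_\Omega(Z^{I'}\phi)$ or $R_\Omega1$, with $|I'|\le s$, where $\Omega$ depends analytically on the derivatives of $\phi$ of order at most $s/2+4$. For large $s$, the Sobolev embedding shows that $R_\Omega:L^2\to H^d$ depends analytically on $\phi\in H^s$. So each $Z^I\V$ is analytic with values in $H^d$, and $\V$ is analytic with values in $H^{s+d}$. \hfill$\Box$

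\end{document}
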